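\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\cone}{cone}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title{Tame $A_\infty$-categories and Fukaya categories of orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the proper $A_\infty$-categories of tame representation type that are generated by a silting object or by a simple-minded collection. Apart from the derived categories of the hereditary algebras of types $\mathbf E$ and $\widetilde{\mathbf E}$ and of the tubular algebras, they are partially wrapped Fukaya categories of graded orbifold surfaces, or belong to one explicit family of deformations of these. This determines the derived tame connective dg algebras which are proper, and those which are smooth with finite-dimensional $H^0$.
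\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about recognising the partially wrapped Fukaya categories of orbifold surfaces among all triangulated categories. Amiot and Plamondon \cite{AP} obtain such a category from the skew-group $A_\infty$-category of a graded marked surface \cite{HKK} with an involution. Other constructions are due to Barmeier, Schroll and Wang \cite{BSW1} and to Cho and Kim \cite{CK}. The proper categories so obtained are the perfect derived categories of the graded skew-gentle algebras. Their indecomposable objects are given by curves and depend on at most one parameter, so these categories are \emph{tame}. We prove a converse: with few exceptions, tameness forces the orbifold to exist.

We work over an algebraically closed field $k$ of any characteristic. Tameness is defined in Definition~\ref{d:tame}.

\begin{theorem}\label{t:main}
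Let $\cT$ be a connected, proper, split-closed triangulated $A_\infty$-category, generated either by a silting object or by a finite simple-minded collection. Then $\cT$ is tame if and only if it is quasi-equivalent to $\per R$, where $R$ is one of the following:
\begin{enumerate}
\item a hereditary algebra of type $\mathbf E_n$ or $\widetilde{\mathbf E}_n$ ($n=6,7,8$), or a tubular algebra;
\item a finite-dimensional graded skew-gentle algebra;
\item a closed gluing (Definition~\ref{d:closed}) of two graded skew-gentle algebras with one marked point each.
\end{enumerate}
If $\cT$ is smooth, then (3) does not occur.
\end{theorem}

In characteristic different from $2$, the categories in (2) are the Fukaya categories above. The dg algebras in (3) are explicit triangular matrix algebras, and each is a deformation of a graded skew-gentle algebra. In the geometric picture of \cite{BSW2}, this deformation closes up the last boundary component carrying a stop into an orbifold point.

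The two hypotheses on generators are Koszul dual to each other. The first holds for $\per A$, where $A$ is any proper connective dg algebra. The second holds for the finite-dimensional derived category of a smooth connective dg algebra with finite-dimensional $H^0$, and for that of a complete algebra of finite global dimension, such as the Gelfand order. Nothing is assumed about the higher multiplications. It is part of the conclusion that, outside (3), there is a formal generator.

Earlier classifications treat particular classes of associative algebras. Vossieck \cite{Vo} classified the derived discrete algebras, and Fushimi and Xing \cite{FuX} extended this to non-positively graded algebras. Derived tameness has been studied for tree algebras by Br\"ustle \cite{Br} and Geiss \cite{Ge}, where the list (1) already appears. It has also been studied for complete algebras with at most two simple modules \cite{BDF}, for Nakayama algebras \cite{BGV} and, recently, for monomial algebras \cite{FoX}. We do not use these results.

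The proof has two parts. First, dimension counts show that $\cT$ has a semiorthogonal decomposition into pieces of three kinds (Theorem~\ref{t:sod}). On a surface these are an arc, a loop around a puncture, and a handle. Second, a loop determines a functor to vector spaces on everything semiorthogonal to it. We show that this functor counts the ends of arcs at a marked point, and rebuild the surface from it (Theorem~\ref{t:attached}). Orbifold points appear when a certain extension does not split. This is the mechanism found in \cite{BSW2}, by which a boundary component with one stop deforms into an orbifold point.

Some hypothesis on generators is needed, since the derived category of an elliptic curve is tame. We do not treat algebras which are neither smooth nor proper, nor the question of when two members of the list are equivalent.

Section~\ref{s:tame} defines tameness and sets up the dimension counts. Section~\ref{s:sod} constructs the decomposition. Section~\ref{s:sg} collects what we need on graded skew-gentle algebras, and Section~\ref{s:attached} studies the categories attached to a loop. The classification is completed in Section~\ref{s:class}.

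\section{Tame $A_\infty$-categories}\label{s:tame}

\subsection{Conventions}
A \emph{category} is a proper split-closed triangulated $A_\infty$-category, which we may take to be a dg category. It is \emph{connected} if it is non-zero and not a product. We write $\hom(X,Y)$ for the morphism complex and $\Hom(X,Y)$ for its total cohomology, and put
\[
h(X,Y)=\dim\Hom(X,Y),\qquad h(X)=h(X,X).
\]
A \emph{module} is an exact functor to $D^b(k)$, and dimensions always refer to total cohomology. Tensor products of complexes are derived. We omit shifts when they play no role, and we use dual statements freely.

We write $\gen X$ for the thick subcategory generated by $X$. We write $\gen{\cC_1,\dots,\cC_n}$ for a semiorthogonal decomposition with $\Hom(\cC_j,\cC_i)=0$ for $i<j$. The \emph{projection} of $Y$ to $\cC$, if it exists, is the object $Y_\cC\in\cC$ representing $\hom(-,Y)|_\cC$. If all objects of $\cC'$ have projections to $\cC$, then $\gen{\cC,\cC'}=\gen{\cC'',\cC}$, where $Y\mapsto\cone(Y_\cC\to Y)$ is an equivalence $\cC'\to\cC''$. This operation and its dual are called \emph{mutation through} $\cC$.

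A \emph{system} is a finite set of indecomposable objects, pairwise non-isomorphic up to shift. We use its strictly unital minimal model, with operations $\mu^n$, and denote by $J$ the radical of its graded endomorphism algebra.

\begin{definition}
A system is \emph{negative} if $J$ lies in degrees $\le0$, \emph{positive} if $J$ lies in degrees $\ge1$, and \emph{definite} if it is one or the other.
\end{definition}

A generating negative system is a basic silting object, and a generating positive system is a simple-minded collection. Since $\mu^n$ has degree $2-n$, a definite system has the following property.
\begin{itemize}
\item[(D)] An operation with inputs in $J$ takes its value in $J$. In absolute value, the degree of the output exceeds that of any given input, unless the operation is $\mu^2$ and the other input has degree $0$.
\end{itemize}

\subsection{Numbers of parameters}
Let $X_1,\dots,X_n$ be objects and $V=\bigoplus V_i\otimes X_i$, with $V_i$ graded vector spaces. The \emph{size} of $V$ is $\sum\dim V_i$. A \emph{family} on $V$ is an irreducible variety $Z\subset\hom^1(V,V)$ of Maurer--Cartan elements, all strictly triangular for a fixed decomposition of $V$. Isomorphism of the corresponding twisted complexes is a constructible relation. The \emph{number of parameters} of $Z$ is the codimension of a general isomorphism class.

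\begin{definition}\label{d:tame}
A category is \emph{tame} if, for each finite set of objects, the number of parameters of a family is bounded by a constant times the size.
\end{definition}

Tameness passes to subcategories and to the opposite category. It suffices to check it on one set of generators. Indeed, a twisted complex of twisted complexes is a twisted complex of proportional size, and adding a fixed summand does not change the number of parameters. For a finite-dimensional algebra $A$, the category $\per A$ is tame if and only if $A$ is derived tame \cite[Section 4]{Dr}.

\subsection{Dimension counts}
We use a form of the classical argument of Tits. Let $V$ be a direct sum of \emph{blocks} $U\otimes X[n]$, with $U$ a vector space. Consider subspaces of $\hom(V,V)$ which are sums of spaces $R\otimes\Hom_k(U,W)$, one for each pair of blocks. Put $d_\delta f=\sum\mu(\delta,\dots,\delta,f,\delta,\dots,\delta)$. Suppose that we have such subspaces with the following properties, whatever the dimensions of the blocks:
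\begin{itemize}
\item a space $L\subset\hom^1$ of strictly triangular elements, with a projection $\pi$ onto $L$;
\item a subspace of $\hom^2$ containing $\sum\mu(\delta,\dots,\delta)$ for all $\delta\in L$;
\item a subspace of $\hom^0$ on which $\pi d_\delta$ vanishes for all $\delta\in L$.
\end{itemize}
We call the dimensions of the first two spaces the numbers of \emph{variables} and of \emph{equations}, and the codimension of the third the number of \emph{symmetries}.

\begin{lemma}\label{l:tits}
In a tame category, the number of variables is at most the number of equations plus the number of symmetries.
\end{lemma}
\begin{proof}
Call these numbers $v,q,g$. The Maurer--Cartan locus in $L$ has a component $Z$ of dimension at least $v-q$. Let $Y\subset Z$ be a smooth connected subvariety contained in one isomorphism class, and let $\delta\in Y$. The complexes $\hom((V,\delta),(V,y))$, for $y\in Y$, have cohomology of constant dimension, so their differentials have constant rank. Hence the identity extends near $\delta$ to a family of cocycles. Differentiating, we see that every tangent vector $\xi\in T_\delta Y\subset L$ has the form $d_\delta f=\pi d_\delta f$. Thus $\dim Y\le g$, and $Z$ has at least $v-q-g$ parameters. Multiplying all blocks by $n$ multiplies this number by $n^2$ and the size by $n$.
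\end{proof}

Below, blocks are placed in the degrees that give the variables degree one. We write $u_i=\dim U_i$ and $w_i=\dim W_i$. Components of $f$ which are identity morphisms between different blocks will never contribute to $\pi d_\delta f$.

\begin{lemma}\label{l:tent}
Let $e,e'$ be integers. Let $(\alpha_j,\beta_j)$ be a non-empty finite family of pairs of integers, with the $\beta_j-\alpha_j$ all positive or all negative. There are finitely supported $u,w:\mathbb Z\to\mathbb N$ with
\[
\sum_{i,j}w_i(u_{i+\alpha_j}-u_{i+\beta_j})>\sum_iu_i(u_i-u_{i+e})+\sum_iw_i(w_i-w_{i+e'}).
\]
\end{lemma}
\begin{proof}
Take $u_i=\max(0,N-|i|)$, and $w_i=u_{i-N}$ or $w_i=u_{i+N}$ according to the sign. The left side is $\frac12N^2\sum|\beta_j-\alpha_j|+O(N)$, and the right side is $O(N)$.
\end{proof}

\begin{lemma}\label{l:so}
Let $\Hom(Y,X)=0$ in a tame category. Let $e_X$ and $e_Y$ be the dimensions of the images of $\End X$ and $\End Y$ in $\End_k\Hom(X,Y)$. Then
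\[
h(X,Y)^2\le4e_Xe_Y\le4h(X)h(Y).
\]
\end{lemma}
\begin{proof}
Work in the minimal model, with blocks $k^a\otimes X[i]$ and $k^b\otimes Y[i]$ for $1\le i\le N$. Take as variables all morphisms of degree one from the former to the latter. There are no equations, and only $\End X$ and $\End Y$ give symmetries, through $\mu^2$. Dividing by $N$ and letting $N\to\infty$, we get $ab\,h(X,Y)\le a^2e_X+b^2e_Y$ for all $a,b$.
\end{proof}

\section{Loops, handles and semiorthogonal decompositions}\label{s:sod}

All categories in this section are tame.

\subsection{Loops}
An object $X$ is \emph{exceptional} if $h(X)=1$. An indecomposable object $P$ with $h(P)=2$ will be called a \emph{loop}; such objects are called spherelike in \cite{HKP}. Then $\End P=E=k[x]/(x^2)$, where $x=x_P$, and there are no higher operations for degree reasons. The \emph{sign} of $P$ is negative if $|x|\le0$ and positive otherwise. The indecomposable objects of $\gen P$ are the twisted complexes $P_n=(P\xrightarrow{x}\cdots\xrightarrow{x}P)$ with $n$ terms, and $h(P_n)=2n$.

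A minimal $A_\infty$-module $M$ over $E$ is a differential on $M\otimes k[[s]]$, where $s$ is dual to $x$. By the Smith normal form, a finite-dimensional such module is a sum of \emph{trivial} modules $k$ and \emph{strings} $E_j$, $j\ge1$. Here $E_j$ has basis $m_0,m_1$ and the single operation $\mu^{j+1}(m_0,x,\dots,x)=m_1$. Thus $E_1$ is free, and $M$ is perfect exactly when it has no trivial summand. If $\hom(P,Y)=k^r\oplus\bigoplus_l E_{j_l}$, then
\begin{equation}\label{e:growth}
h(P_n,Y)=nr+2\sum_l\min(n,j_l).
\end{equation}

\begin{proposition}\label{p:local}
A member of a definite system is exceptional or a loop.
\end{proposition}
\begin{proof}
We may assume that the system has one member. Suppose that $\dim J\ge2$. Choose $0\ne s\in J$ whose degree has the largest absolute value and which is annihilated on both sides by the degree zero part of $J$. By (D), every operation on $J$ with $s$ as an input vanishes.

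We first show that $J/J^2$ has dimension at most one in each degree. Let $a,b$ have the same degree and be independent modulo $J^2$. Take one-dimensional blocks $U_i,W_i$ for $1\le i\le N$, with variables $a,b:U_i\to W_i$ and $s:W_i\to U_{i+1}$. Let $\pi$ kill $J^2$ in the components $U_i\to W_i$. There are no equations, since variables of the first kind are not composable. For radical $f$, the only terms of $d_\delta f$ are $\mu^2(\delta,f)$, $\mu^2(f,\delta)$ and $\mu^3(\delta,f,\delta)$, and only variables of the first kind occur in them. Each term has its source in some $U_i$ or its target in some $W_i$, and lies in $J^2$ or in a degree other than $|a|$. So $\pi$ kills it. We have $3N-1$ variables and $2N$ symmetries, contrary to Lemma~\ref{l:tits}.

Now choose $y\in J$ in the same way as $s$, but modulo $ks$. Every operation on $J$ with input $y$ has its value in $ks$. The maps $r\mapsto ry$ and $r\mapsto yr$ on $J$ vanish on $J^2$ and outside degree $|s|-|y|$. By the first step, they factor through a common quotient of $J$ of dimension at most one. Take variables $y:U_i\to W_i$, $s:U_i\to U_{i+1}$ and $s:W_i\to W_{i+1}$. There are no equations. The symmetries are the endomorphisms of the blocks, together with that quotient in the components $W_i\to U_{i+1}$. Lemma~\ref{l:tent} with $(\alpha,\beta)=(0,1)$ gives a contradiction.
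\end{proof}

\subsection{Morphisms from a loop}

\begin{proposition}\label{p:free}
Let $P$ be a loop. Let $Q$ be exceptional, or a loop of the same sign as $P$, with $\Hom(Q,P)=0$. Then $M=\Hom(P,Q)$ is zero or free of rank one as a bimodule over $\End Q$ and $\End P$.
\end{proposition}
\begin{proof}
Let $Q$ be exceptional. Then $\dim M\le2$ by Lemma~\ref{l:so}, so it suffices to exclude a summand $km_0$ or $E_j$ with $j\ge2$. Take variables $x:U_i\to U_{i+1}$ and $m_0:U_i\to W_i$. The only possible equations are $m_1:U_{i-j}\to W_i$, and the symmetries are the endomorphisms of the blocks. Let $u_i=2i$ for $0\le i\le N$, and let $u_i$ then decrease to zero in steps of one. Let $w_i=2$ for $2\le i\le N$, and let all other blocks be zero. The variables exceed the equations and symmetries by at least
\[
\sum w_i(u_i-u_{i-2}-w_i)-\tfrac12\sum(u_{i+1}-u_i)^2=4(N-1)-3N,
\]
which is positive for $N=5$.

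Now let $Q$ be a loop and $M\neq0$. Lemma~\ref{l:so} gives $h(P_n,Q)\le4\sqrt n$. By \eqref{e:growth} for large $n$ and for $n=1,2$, the $\End P$-module $M$ is either one string or free of rank two. The same holds over $\End Q$.

We note that the category $\cT_0$ of morphisms in $\gen P$ is not tame. It is generated by two copies of $P$, with morphisms $m$ and $mx=xm$ from the first to the second. Take variables $x:U_i\to U_{i+1}$, $x:W_i\to W_{i+1}$ and $m:U_i\to W_i$. The equations are $mx:U_{i-1}\to W_i$, the symmetries are the endomorphisms of the blocks, and Lemma~\ref{l:tent} applies.

Suppose that $M=E_j$. If $x_P$ and $x_Q$ both act by zero, then $j\ge2$, and $\End(\cone m_0)$ has basis $1,x_P,x_Q,m_1$, the last in degree $2+j(|x_P|-1)$. This is definite, contrary to Proposition~\ref{p:local}. So by duality we may assume that $j=1$. The projection $\psi:\gen Q\to\gen P$ then sends $Q$ to $P$. It replaces a differential $t\otimes x_Q$ by $\theta(t)\otimes x_P$, for a power series $\theta$ without constant term. We have $\theta\ne0$, because $M$ is a string over $\End Q$. Since $k[[t]]$ is finite and free over $k[[\theta]]$, every object of $\gen P$ is a summand of some $\psi Y$. The functor $\gen{P,Q}\to\cT_0$ sending $\cone(X\to Y)$ to $X\to\psi Y$ therefore lifts all morphisms between two fixed objects of $\gen P$, after adding a fixed summand of proportional size. There are only finitely many objects of $\gen P$ on given blocks, so $\gen{P,Q}$ is not tame, a contradiction.

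Thus $M$ is free of rank two on each side, and it remains to show that $x_QMx_P\ne0$. Otherwise $x_P$ and $x_Q$ induce two isomorphisms $M/Mx_P\to Mx_P$, necessarily of the same degree. Choose homogeneous generators $m,m'$ with $x_Qm\in k\,mx_P$. We can arrange that $|m'|\ge|m|$ in the positive case and $|m'|\le|m|$ in the negative case. Then $\End(\cone m)$ has dimension four, with radical in degrees
\[
|x_P|,\qquad 1+|m'|-|m|,\qquad 1+|m'|-|m|+|x_P|.
\]
This contradicts Proposition~\ref{p:local}, unless the sign is negative and $|m'|=|m|$. In that case all higher operations vanish for degree reasons, and the count made for $\cT_0$ applies to $m$.
\end{proof}

\begin{lemma}\label{l:zigzag}
Let $\{P,Q\}$ be a definite system of loops with $|x_P|,|x_Q|\ne1$, and suppose that $h(P,Q)=h(Q,P)>0$. Then some operation $\mu(x_Q,\dots,x_Q,m,x_P,\dots,x_P)$ with $m\in\Hom(P,Q)$ is non-zero, where either sequence of $x$'s may be empty.
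\end{lemma}
\begin{proof}
Suppose not. Take blocks $U_i\otimes P[-i]$ and $W_i\otimes Q[-i]$. The variables are all components of degree one in $x_P$, $x_Q$ and $\Hom(P,Q)$. There are no equations. The symmetries are the endomorphisms of the blocks and the components in $\Hom(Q,P)$. Choose homogeneous bases $m_j$ of $\Hom(P,Q)$ and $n_j$ of $\Hom(Q,P)$, and apply Lemma~\ref{l:tent} with $\alpha_j=|m_j|-1$ and $\beta_j=-|n_j|$.
\end{proof}

\subsection{Decomposition into pieces}

\begin{definition}
A \emph{handle} is a graded algebra with vertices $P,Q$, arrows $\alpha,\gamma:P\to Q$ and $\beta:Q\to P$ of any degrees, and relations $\alpha\beta=0=\beta\gamma$. It is smooth, and $P$ and $Q$ are loops. A \emph{piece} is a category generated by an exceptional object or a loop, or the perfect category of a handle. A \emph{decomposition into pieces} is a semiorthogonal decomposition whose components are pieces, and in which all generating loops have the same sign.
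\end{definition}

By Proposition~\ref{p:free}, adjacent pieces can always be mutated through each other.

\begin{theorem}\label{t:sod}
A tame category $\cT$ generated by a definite system has a decomposition into pieces.
\end{theorem}
\begin{proof}
We use induction on the number of members, and consider all generating systems with this number of members and the given sign. It suffices to find a piece $\cC$, generated by part of such a system, to which every object has a projection. Indeed, we then have $\cT=\gen{\cT/\cC,\cC}$. The images of the other members form a generating system of $\cT/\cC$ of the same sign, by silting reduction \cite[Theorem 2.37]{AI} or by passing to the quotient $t$-structure \cite[Proposition 2.20]{AGH}. Projections to smooth pieces always exist. By Proposition~\ref{p:local}, we may therefore assume that all members of all these systems are loops, and that no two form a handle.

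Choose a system and a member $P$ for which $|x_P|$ has the least possible absolute value. Since $J$ is nilpotent, we may also assume that $x_P$ does not factor through $x_Q$ for any other member $Q$. We claim that $\hom(P,Q)$ is perfect over $E=\End P$ for every member $Q$, so that $\cC=\gen P$ will do. Suppose instead that it has $r\ge1$ trivial summands.

If $|x_P|=1$, apply the first count of Proposition~\ref{p:free} to a trivial summand $km_0$. By (D), the element $x_P$ is not the value of an operation on $J$, and operations with input $m_0$ have degree greater than $|m_0|$. So there are no new symmetries, and we have a contradiction.

Now let $p=\bigl|1-|x_P|\bigr|\ge1$. We mutate the system repeatedly at $P$, in the sense of \cite{AI} or \cite[Section 7]{KY}. Each step replaces every other member by the cone of the next degree of its minimal resolution by copies of $P$, suitably shifted. After enough steps the strings have disappeared, and $Q$ has become a loop $Q'$ for which $M=\hom(P,Q')$ is the trivial module $k^r$. After $np$ further steps it has become the loop $Y_n=\cone(M\otimes P_n\to Q')$, and again $\hom(P,Y_n)=k^r$.

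Put $N=\hom(Q',P)$. By \eqref{e:growth}, we have $h(M\otimes P_n,Y_n)=nr^2$. As the identity of $Q'$ does not factor through $\gen P$, we have $0\le h(Q',Y_n)-r\,h(Q',P_n)\le2$. Since $h(Y_n)=2$, it follows that
\[
-4\le r\bigl(h(Q',P_n)-nr\bigr)\le2\qquad\text{for all }n.
\]
By the dual of \eqref{e:growth}, either $N=k^r$, or $r=1$ and $N=k\oplus E_1$. Next, $\End Y_1$ is computed by the complex
\[
M\otimes N\xrightarrow{\ \rho\ }\End Q'\oplus(\End_kM\otimes E)\longrightarrow\End_kM.
\]
The second map is onto, so there is no higher differential. The map $\rho$ is given by the two compositions, and its image lies in $kx_{Q'}\oplus(\End_kM\otimes x_P)$. From $h(Y_1)=2$ we get $2\operatorname{rank}\rho=r^2+r\dim N$. There are three cases.

\emph{Case 1: $r=1$ and $\dim N=3$.} Write $M=k\beta$. As $\rho$ has rank two, there are homogeneous $\alpha,\gamma\in N$ with $\beta\alpha=x_{Q'}$, $\alpha\beta=0$, $\gamma\beta=x_P$ and $\beta\gamma=0$. Since $x_PN\ne0$, we have $\gamma\beta\alpha\ne0$. So $\End(Q'\oplus P)$ is a handle. Its minimal bimodule resolution \cite{Ba} has length three, and the last term corresponds to the path $\alpha\beta\gamma$. No element of $N$ has degree $|\gamma\beta\alpha|-1$, because $|x_P|,|x_{Q'}|\ne1$. Thus $HH^{n,2-n}=0$ for $n\ge3$, and the handle is formal \cite[Theorem 4.7]{ST}. This was excluded.

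\emph{Case 2: $r=\dim N=1$.} By (D), all operations of $x_P$ and $x_{Q'}$ on $M$ vanish, contrary to Lemma~\ref{l:zigzag}.

\emph{Case 3: $r=\dim N\ge2$.} Here $\rho$ is injective. An element $n\neq0$ with $nM=0$ would give an embedding of $M\otimes n$ in $kx_{Q'}$. Hence the pairing
\[
\Hom(Y,P)\otimes\Hom(P,Y)\to k,
\]
which takes the coefficient of $x_P$, is perfect for $Y=Q'$. It is perfect for $Y=P$, hence on $\gen{P\oplus Q'}$, and in particular for the original $Q$. Let $m\in\Hom(P,Q)$. Then $mx_P=0$, since otherwise $nm$ would be invertible for some $n$. Also $x_Qm=0$, since otherwise $x_P$ would factor through $x_Q$. Finally, the pairing and definiteness confine $\Hom(P,Q)$ to degrees between $0$ and $|x_P|$. By the minimality of $|x_P|$, an operation with two or more inputs from $\{x_P,x_Q\}$ leaves this range. This contradicts Lemma~\ref{l:zigzag}.
\end{proof}

\section{Graded skew-gentle algebras and their boundary modules}\label{s:sg}

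\subsection{Presentations}
We use the description of Burban and Drozd \cite{BD}; see \cite[Section 1.2]{QZZ} for the graded case. Take a finite set of \emph{marked points}, and at each of them a finite ordered set of \emph{half-edges}. Take an involution $\ell\mapsto\ell'$ of the set of all half-edges. Its free orbits are the \emph{edges}. Its fixed points are called \emph{special}, and correspond to the orbifold points. Let $W_\ell$ be $k^2$ if $\ell$ is special and $k$ otherwise, placed in any one degree. Put $F_c=\bigoplus_{\ell\text{ at }c}W_\ell$.

The \emph{graded skew-gentle algebra} $\Lambda\subset\prod_c\End_kF_c$ consists of the maps which send each $W_\ell$ into $\bigoplus_{j\ge\ell}W_j$ and satisfy two conditions. The diagonal blocks at the two halves of an edge are equal, and the diagonal block at a special half-edge is a diagonal matrix. Thus $\Lambda$ has one vertex for each edge and two for each special half-edge. We call the $F_c$ its \emph{boundary modules}. A \emph{presentation} of a category is a quasi-equivalence with some $\per\Lambda$.

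For example, a loop is one edge at one marked point, and $k\times k$ is one special half-edge. A handle has one marked point, with half-edges in the order $P,Q,P,Q$.

\begin{lemma}\label{l:glue}
Let $F_c$, $c\in I$, be modules on $\cD=\gen{\cD_1,\cD_2}$. Suppose that their non-zero restrictions to each $\cD_i$ are the boundary modules of distinct marked points in a presentation of $\cD_i$. Suppose that $\Hom(X,Y)\to\bigoplus_c\Hom(F_cX,F_cY)$ is bijective for $X\in\cD_1$ and $Y\in\cD_2$. Then concatenating the half-edges at each $c$ gives a presentation of $\cD$ in which the non-zero $F_c$ are boundary modules.
\end{lemma}
\begin{proof}
The category with its modules is determined by the two restrictions, the gluing bimodule, and the map from this bimodule to $\bigoplus_c\hom(F_c-,F_c-)$. This map is a quasi-isomorphism both for $\cD$ and for the concatenated algebra.
\end{proof}

\subsection{Boundary arcs}
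Let $\ell_0$ be the first half-edge at a marked point $a$, and let $\ell_{i+1}$ be the successor of $\ell_i'$. This is the walk of \cite{AG}. The rule is injective and never returns $\ell_0$. So the walk stops, when some $\ell_n'$ is the last half-edge at a marked point $a^+$. The map $a\mapsto a^+$ is a permutation. Let $Y_i$ be the vertex of $\ell_i$, or the sum of its two vertices if $\ell_i$ is special.

\begin{lemma}\label{l:face}
There is a twisted complex $B_a=(Y_0\to\cdots\to Y_n)$ with $\hom(B_a,-)\simeq F_a$ and $\hom(-,B_a)\simeq F_{a^+}^*$. Moreover $\dim F_c(B_a)=\delta_{c,a}+\delta_{c,a^+}$.
\end{lemma}
\begin{proof}
The projective module of $Y_i$ maps onto $\bigoplus_{j\ge\ell_i}W_j$ with kernel $\bigoplus_{j>\ell_i'}W_j$. Splicing these sequences resolves $F_a$, and the differentials of $B_a$ are rank one maps $W_{\ell_i'}\to W_{\ell_{i+1}}$. The same construction for $\Lambda^{\mathrm{op}}$, starting at $\ell_n'$, gives the same complex read backwards. Finally, the complex $\bigoplus_cF_c(B_a)$ has terms of dimension two and differentials of rank one. Its cohomology has one class in $W_{\ell_0}$ and one in $W_{\ell_n'}$.
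\end{proof}

So $B_a$ is exceptional if $a^+\ne a$. If $a^+=a$, then $B_a$ is a loop, except when the only half-edge at $a$ is special; in that case $\End B_a=k\times k$. When $B_a$ is a loop, its radical is represented by a morphism $x_a:Y_0\to Y_n$, namely a path from $\ell_0$ to $\ell_n'$ at $a$. We have $x_a^2=0$ at the chain level, and
\begin{equation}\label{e:degree}
|x_a|=n+\sum_{\alpha\text{ at }a}|\alpha|-\sum_{\alpha\text{ in the walk}}|\alpha|,
\end{equation}
where $\alpha$ runs over \emph{arrows}, that is, pairs of consecutive half-edges.

\begin{lemma}\label{l:handle}
Let $N\ne0$ be a module over a handle. Suppose that $N(P)$ and $N(Q)$ are each zero or free of rank one, over $\End P$ and $\End Q$ respectively. Then $N$ is the boundary module.
\end{lemma}
\begin{proof}
As $x_P=\beta\alpha$ and $x_Q=\gamma\beta$, both spaces are non-zero. Let $p$ generate $N(P)$. Since $\beta\alpha p\ne0$ and $\beta x_Q=0$, the element $\alpha p$ generates $N(Q)$. As $\beta\gamma p=0$, we can subtract a multiple of $\beta\alpha p$ from $p$ to get $\gamma p=0$. Here $B_a=(P\xrightarrow{\gamma}Q\xrightarrow{\beta}P\xrightarrow{\alpha}Q)$. In the spectral sequence computing $N(B_a)$, the second page consists of $p$ in the first column and $\gamma\beta\alpha p$ in the last. Their total degrees differ by three, so $p$ lifts to a cocycle. The corresponding morphism $F_a\to N$ sends the generator to $p$, and is a quasi-isomorphism.
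\end{proof}

The next lemma is an algebraic form of removing a stop.

\begin{lemma}\label{l:remove}
Suppose that $a^+=b\ne a$, and that the half-edges at $b$ belong, in order, to edges $Z_0,\dots,Z_m$ whose other halves are at $a$. Define $\bar\Lambda$ by deleting $b$ and $Z_0$, and putting the other half-edges of $b$, in their order, at the place which $Z_0$ occupied at $a$. Then $\per\Lambda=\gen{B_a,\per\bar\Lambda}$. The module $F_b$ vanishes on $\per\bar\Lambda$, and the other $F_c$ restrict to the corresponding boundary modules.
\end{lemma}
\begin{proof}
Let $w_{ij}:Z_i\to Z_j$ be the paths at $b$. Let $\cD$ be generated by the objects $\bar Z_j=\cone(w_{0j})$ for $j\ge1$ and by the vertices other than the $Z_j$. Then $F_b$ vanishes on $\cD$, so $\Hom(\cD,B_a)=0$ by Lemma~\ref{l:face}.

Paths at other marked points compose to zero with the $w_{ij}$. So between components of these generators they give independent cohomology classes. The rest of $\hom(\bar Z_i,\bar Z_j)$ is spanned by $1_{Z_0}$ and $w_{0j}$, and by $w_{ij}$ if $i\le j$. Its cohomology is spanned by $(1_{Z_0},w_{ij})$ if $i\le j$, and is zero otherwise. Regard the copy of $Z_0$ in $\bar Z_j$ as the moved half-edge. Then these cocycles compose as in $\bar\Lambda$, and act on the $F_c$ as on its boundary modules. Hence $\cD\simeq\per\bar\Lambda$.

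The last term of $B_a$ is $Z_m$. The other occurrences of the $Z_j$ come in consecutive pairs joined by some $w_{j,j+1}$, whose cones lie in $\cD$. So $B_a$ and $\cD$ generate $Z_m$, and hence all the $Z_j$.
\end{proof}

\subsection{Closed gluings}

\begin{definition}\label{d:closed}
For $i=1,2$, let $a_i$ be a marked point of a graded skew-gentle algebra $\Lambda_i$ such that $B_i=B_{a_i}$ is a loop. Suppose that $|x_{a_1}|+|x_{a_2}|=1$. For $t\in k$, let $R_t$ be the triangular dg algebra with diagonal entries $\Lambda_1,\Lambda_2$ and bimodule
\[
\bigl(\hom(B_2,-)\otimes_k\hom(-,B_1),\ d+t\,x_{a_2}\otimes x_{a_1}\bigr).
\]
We call $R_1$ the \emph{closed gluing} of $\Lambda_1$ and $\Lambda_2$.
\end{definition}

By Lemma~\ref{l:face}, $R_0$ is quasi-isomorphic to the graded skew-gentle algebra obtained by concatenating $a_1$ and $a_2$.

\begin{lemma}\label{l:scale}
For at least one $i$, the set of arrows at $a_i$ differs from the set of arrows in its walk. Consequently the $R_t$ with $t\ne0$ are identified by rescaling one arrow.
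\end{lemma}
\begin{proof}
If the two sets agree, then they are non-empty because $B_i$ is a loop, and \eqref{e:degree} gives $|x_{a_i}|\ge1$. This cannot hold for both $i$. Rescaling by $t$ an arrow which lies in just one of the two sets multiplies $x_{a_i}$ by $t^{\pm1}$.
\end{proof}

\begin{proposition}\label{p:tame}
If $R$ is a graded skew-gentle algebra or a closed gluing, then $\per R$ is tame.
\end{proposition}
\begin{proof}
Let $V$ be a sum of shifts of vertices. Consider all solutions of $d\delta+\delta^2=0$ in $\hom^1(V,V)$, triangular or not, with the gauge action of the group $\Gamma$ of units of $\hom^0(V,V)$. It suffices to bound the number of parameters of $\Gamma$-orbits linearly in the size.

Let $R$ be skew-gentle. After splitting off contractible summands, $\delta$ is a collection of differentials on the spaces $F_c(V)$ which strictly increase the filtrations by half-edges. A filtered complex of vector spaces is a sum of complexes of dimensions one and two. Once these are fixed, it remains to classify the identifications of graded pieces along the edges, and the splittings at the special half-edges. This is the reduction to a bunch of semichains of \cite{BD,QZZ}. The indecomposable representations of such a bunch form, in each dimension, finitely many families with at most one parameter \cite{CB1,De}. This gives the bound.

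The same bound holds for $R_0$. A solution for $R_0$ consists of solutions for $\Lambda_1$ and $\Lambda_2$ and a cocycle in the twisted bimodule, which the gauge group changes by arbitrary coboundaries. Its bimodule is a finite resolution of $F_{a_2}\otimes F_{a_1}^*$, so the orbits are those of the concatenated algebra.

For $R_1$ we use the degeneration argument of \cite{CB2}. Let $Z$ be a family, let $Z_1$ be the closure of $\Gamma Z$, and let $s$ be the dimension of a general stabiliser. Then $Z$ has at most $\dim Z_1-\dim\Gamma+s$ parameters. Transport $Z_1$ to each $R_t$ with $t\ne0$ by Lemma~\ref{l:scale}, and take the closure of the union in $k\times\hom^1(V,V)$. A triangular element has $0$ in the closure of its orbit, so this closure contains every point $(t,0)$. Its fibre at $t=0$ is therefore non-empty, of dimension at least $\dim Z_1$, with stabilisers of dimension at least $s$. The bound for $R_0$ gives the bound for $Z$.
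\end{proof}

\section{Categories attached to a loop}\label{s:attached}

Let $P$ be a loop in a tame category, and put $E=\End P$. Let $\cC$ be a subcategory with $\Hom(\cC,P)=0$. Suppose that $\cC$ has a decomposition into pieces whose generating loops, if any, have the sign of $P$. Define a module on $\cC$ by
\[
F(Y)=\hom(P,Y)\otimes_Ek.
\]
Call $Y\in\cC$ \emph{small} if it is exceptional or a loop of the sign of $P$. By Proposition~\ref{p:free}, $\hom(P,Y)$ is then free over $E$, and $F(Y)$ is zero or free of rank one over $\End Y$. Call an object or a piece \emph{attached} if $F$ is non-zero on it.

\begin{theorem}\label{t:attached}
After mutations, $\cC=\cC'\times\cC''$, where $\cC'$ is generated by the attached pieces and $\cC''$ by the others. If $\cC'\ne0$, then it has a presentation in which $F$ is a boundary module.
\end{theorem}

\subsection{Attaching the pieces}

\begin{lemma}\label{l:proj}
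Let $Y$ be semiorthogonal to a handle. Suppose that $Y$ is exceptional, or a loop of the same sign as both vertices of the handle. Then the projection of $Y$ to the handle, and the dual projection, lie in $\gen{B_a}$.
\end{lemma}
\begin{proof}
By Proposition~\ref{p:free} and Lemma~\ref{l:handle}, the module $\hom(Y,-)\otimes_{\End Y}k$ on the handle is zero or $F_a$. The module $\hom(Y,-)$ is an extension of at most two copies of it. The other statement is dual.
\end{proof}

We can now prove the first assertion of Theorem~\ref{t:attached}. On an attached piece we have $F\simeq\hom(B,-)$, where $B$ is the generator, or $B=B_a$ for a handle by Lemma~\ref{l:handle}. The projections of the other pieces lie in $\gen B$, and $F$ kills no non-zero object there. So if an unattached piece is adjacent to an attached one and not orthogonal to it, it becomes attached when mutated through it. Choose mutations that maximise the number of attached pieces. Then each unattached piece can be moved, unchanged, past all the attached ones, so it is orthogonal to them.

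From now on we assume that all pieces are attached.

\subsection{Morphisms between the pieces}
The endomorphism algebra of a system has only one-dimensional simple modules. So it acts on a module of dimension $n$ through an algebra of dimension at most $n(n+1)/2$. We call this the \emph{triangular bound}.

\begin{lemma}\label{l:half}
Let $Y$ be a sum of small objects, and let $e(Y)$ be the dimension of the image of $\End Y$ in $\End_kF(Y)$. Let $X$ satisfy $\Hom(Y,X)=0$ and $x_P\Hom(X,P)=0$. Suppose that composition identifies $\Hom(P,Y)\otimes_E\Hom(X,P)$ with $\Hom(X,Y)$. Let $e'(X)$ be the dimension of the image of $\End X$ in $\End_k\Hom(X,P)$. Then
\[
h(X,P)^2(\dim F(Y))^2\le4e'(X)e(Y).
\]
Moreover, we always have $(\dim F(Y))^2\le2e(Y)$.
\end{lemma}
\begin{proof}
We have $\Hom(X,Y)=F(Y)\otimes\Hom(X,P)$, so the first inequality is Lemma~\ref{l:so}. For the second, take $X=P_2\oplus\dots\oplus P_{N+1}$. Then $h(X,P)=2N$, and $e'(X)\le N(2N+1)$ by the triangular bound. Let $N\to\infty$.
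\end{proof}

\begin{lemma}\label{l:closed}
Let $X$ be an attached small loop, or the sum of two orthogonal attached exceptional objects. Let $Y$ be small and attached.
\begin{enumerate}
\item The ranks of $F$ on $\Hom(X,Y)$ and on $\Hom(Y,X)$ add up to at least $2h(Y)$.
\item If $\Hom(Y,X)=0$, then $\Hom(X,Y)\to\Hom(FX,FY)$ is bijective. The same holds with $X$ and $Y$ exchanged.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\rho$ be the sum of the ranks. We have $\dim F(X)=e(X)=2$. Lemma~\ref{l:half} for $X^n\oplus Y$ gives $(2n+h(Y))^2\le2(2n^2+\rho n+h(Y))$, and (1) follows for large $n$. In (2), the target has dimension $2h(Y)$, and by Lemma~\ref{l:so} the source has at most this dimension.
\end{proof}

Suppose that two exceptional pieces $X_1<X_2$ are orthogonal. If a generator $Y$ lay between them, then by (1) the functor $F$ would be surjective on both $\Hom(X_1,Y)$ and $\Hom(Y,X_2)$, and some composite would be non-zero. So $X_1$ and $X_2$ are adjacent. By (2), neither is orthogonal to a third piece. We merge each such pair into one component, presented by a special half-edge. Call the remaining exceptional pieces \emph{ordinary}. By (2), $F$ is bijective on morphisms from one component to a later one, unless both are ordinary.

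For an ordinary piece $X$, identify $F(X)$ with $k$. Let $G_X$ be the fibre of $\hom(X,-)\to F$, as a module on the later components.

\begin{lemma}\label{l:classes}
For ordinary pieces $X<Y$, we have $h(X,Y)\in\{1,2\}$, and $F$ is non-zero on $\Hom(X,Y)$. The pairs with $h(X,Y)=2$ define an equivalence relation $\sim$. If $X<Y<Z$ are equivalent, then the following map is bijective:
\[
\Hom(Y,Z)\to\Hom(FY,FZ)\oplus\Hom(G_XY,G_XZ).
\]
\end{lemma}
\begin{proof}
Write $G=G_X$. For any exceptional $Y$ in its domain, $G(Y)$ is the value of $F$ on the mutation of $Y$ through $X$. So $\dim G(Y)\le1$. This proves the first assertion, and shows that $X\sim Y$ if and only if $G(Y)\ne0$.

Let $X<Y<Z$. If $X\sim Y$ and $X\sim Z$, then Lemma~\ref{l:so} for $X$ and $Y\oplus Z$ gives $16\le4(2+h(Y,Z))$, so $Y\sim Z$. Dually, $X\sim Z$ and $Y\sim Z$ imply $X\sim Y$. Now let $X\sim Y\sim Z$. The mutation of $Z$ through $Y$ is exceptional, so the cone of $\Hom(Y,Z)\otimes G(Y)\to G(Z)$ has dimension at most one. This map is therefore non-zero, and $X\sim Z$.

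It remains to exclude a homogeneous basis $u,w$ of $\Hom(Y,Z)$ with $F(w)=0=G(w)$. The object $W=\cone w$ is a loop, with $x_W$ induced by $u$. The map $w:\Hom(X,Y)\to\Hom(X,Z)$ kills the line $G(Y)$ and has image in the line $G(Z)$. By Proposition~\ref{p:free}, $\Hom(X,W)$ must then be free of rank one, so this map has kernel $G(Y)$ and image $G(Z)$. But $u$ sends $G(Y)$ into $G(Z)$. Hence $x_W$ acts by zero on $\Hom(X,W)$, a contradiction.
\end{proof}

\subsection{Construction of the orbifold}

\begin{proof}[End of the proof of Theorem~\ref{t:attached}]
Let $\cC_1,\dots,\cC_n$ be the components, and put $\cD_i=\gen{\cC_i,\dots,\cC_n}$. Write $F_a=F$. For each equivalence class $b$, let $X_b$ be its first member and put $F_b=G_{X_b}$. This module has dimension one on the later members of $b$ and vanishes on the other later components. We prove by descending induction that $\cD_i$ has a presentation with two properties:
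\begin{itemize}
\item $F_a$, and the non-zero restrictions of the $F_b$ for which $X_b$ precedes $\cC_i$, are the boundary modules of distinct marked points;
\item every half-edge which is not at $a$ is paired with one at $a$.
\end{itemize}

If $\cC_i$ is not one of the $X_b$, then Lemmas~\ref{l:closed} and~\ref{l:classes} show that Lemma~\ref{l:glue} applies to $\gen{\cC_i,\cD_{i+1}}$.

Let $\cC_i=\gen{X_b}$. On $\cD_{i+1}$, the module $\hom(X_b,-)$ is the fibre of a morphism $\xi:F_a\to F_b[1]$. If $\xi=0$, this module is $F_a\oplus F_b$. We then add an edge which comes first at $a$ and at $b$, where $b$ is a new marked point if $F_b=0$.

Suppose that $\xi\ne0$. Then $\xi$ is a non-zero element of $F_b(B_a)$. By Lemma~\ref{l:face}, we have $a^+=b$, the object $B_a$ is exceptional, and $\xi$ is invertible on it. Thus $X_b$ and $B_a$ are orthogonal. Lemma~\ref{l:remove} gives
\[
\cD_i=\gen{X_b\oplus B_a,\ \per\bar\Lambda}.
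\]
On $\per\bar\Lambda$, both $\hom(X_b,-)$ and $\hom(B_a,-)$ map isomorphically to $F_a$. The other modules $F_c$ under consideration vanish on $X_b$ and on $B_a$. So Lemma~\ref{l:glue} presents $\cD_i$ by adding to $\bar\Lambda$ a special half-edge at $a$. In each case the second property is preserved.
\end{proof}

\subsection{Gluing along a loop}

\begin{proposition}\label{p:final}
Let $\cT=\gen{\per\Lambda_1,\per\Lambda_2}$ be tame and connected, with a decomposition into pieces, where the $\Lambda_i$ are graded skew-gentle. Let $B=B_{a_1}\in\per\Lambda_1$ be a loop. Suppose that the objects of $\per\Lambda_2$ have projections to $\per\Lambda_1$ which lie in $\gen B$, and that $\hom(B,-)\otimes_{\End B}k$ is a boundary module $F_{a_2}$ of $\Lambda_2$. Then $\cT$ is of type (2) or (3) in Theorem~\ref{t:main}.

Moreover, if $c\ne a_1,a_2$ is a marked point of $\Lambda_1$ or $\Lambda_2$, then $\cT$ has a presentation in which the extension of $F_c$ by zero is a boundary module.
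\end{proposition}
\begin{proof}
Put $E=\End B$ and $\Phi=\hom(B,-)$. The gluing bimodule is $\Phi\otimes_E\hom(-,B)$. Compute $F=\Phi\otimes_Ek$ by the bar construction. It then carries a locally nilpotent endomorphism $s$ of degree $1-|x_{a_1}|$, and
\[
\Phi\simeq(F\otimes E,\ d+s\otimes x_{a_1}).
\]
As $k[s]$ is a free algebra, the pair $(F,s)$ is determined up to quasi-isomorphism by the class of $s$ in $\End F_{a_2}=(\End B_{a_2})^{\mathrm{op}}$. This class acts nilpotently on the cohomology of $F$. So either it is zero, or $B_{a_2}$ is a loop and the class is $tx_{a_2}$ with $t\ne0$. In the first case $\cT$ is presented by the concatenation of $a_1$ and $a_2$, and both assertions hold. In the second, $\cT\simeq\per R_1$ by Lemma~\ref{l:scale}, and it remains to prove the last assertion.

By duality, let $c$ belong to $\Lambda_2$. Insert the two halves of a new edge $P$ at the beginning of $c$, graded so that the loop $P$ has the sign of the decomposition. This does not change the walk of $a_2$. So we get a new closed gluing, with perfect category $\gen{P,\cT}$, which is tame by Proposition~\ref{p:tame}. The module that $P$ defines on $\cT$ is the extension of $F_c$ by zero. Apply Theorem~\ref{t:attached}.
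\end{proof}

\section{The classification}\label{s:class}

\subsection{Proof of Theorem~\ref{t:main}}
The categories in (1) are tame by the known description of their indecomposable objects; see \cite{HR} for the tubular case. Those in (2) and (3) are tame by Proposition~\ref{p:tame}.

In (3), Lemma~\ref{l:scale} gives an arrow outside the unique walk of some $\Lambda_i$. The rule defining the walks then has a periodic orbit, which yields a module with an infinite minimal resolution. So $\Lambda_i$ is not smooth, and neither is $\cT$.

Conversely, let $\cT$ be tame, and decompose it into pieces by Theorem~\ref{t:sod}. Since $\cT$ is connected, no non-zero factor of the complement of a first component can have zero projection to that component.

\smallskip\noindent
\emph{Case 1: some piece is a loop $P$.} By mutation, $\cT=\gen{P,\cC}$. Apply Theorem~\ref{t:attached} and then Proposition~\ref{p:final}.

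\smallskip\noindent
\emph{Case 2: some piece is a handle $H$.} Write $\cT=\gen{\per H,\cC}$. By Lemma~\ref{l:proj}, the projection of $\cC$ lies in $\gen{B_a}$. For a vertex $P$ of $H$, the module $\hom(P,B_a)\otimes_{\End P}k$ over $\End B_a$ is one-dimensional, hence trivial. So the loops $P$ and $B_a$ define the same module $F$ on $\cC$. Apply Theorem~\ref{t:attached} to $P$, and Proposition~\ref{p:final} to $B_a$. If $\cT$ and $\cC$ have full exceptional collections, this argument needs no condition on the degrees in $H$.

\smallskip
In the remaining cases $\cT$ has a full exceptional collection.

\smallskip\noindent
\emph{Case 3: $h\le1$ for any two members of any full exceptional collection.} We show by induction that a tame category with this property is a product of derived categories of Dynkin quivers. Write it as $\gen{X,\cC}$. Then $\cC$ is such a product, and each of its indecomposable objects $Y$ belongs to a full exceptional collection. So $\hom(X,-)=\hom(M,-)$ on $\cC$, where $M\in\cC$ satisfies $h(M,Y)\le1$ for all such $Y$.

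In an irreducible root system, the roots outside a hyperplane span the whole space, because their span is stable under all reflections. Hence two non-zero linear forms are both non-zero on some root. Applying this to Euler forms, we see that $M$ has at most one indecomposable summand in each factor of $\cC$. Choose the orientations so that these summands are projective. Then $\gen{X,\cC}$ is the derived category of a forest. By tameness its components are Dynkin or Euclidean. A Euclidean component would give a full exceptional collection with $h=2$, from the canonical algebra. So all components are Dynkin, and $\cT$ is of type (1) or (2).

\smallskip\noindent
\emph{Case 4: some full exceptional collection has two members with $h=2$.} By mutation, $\cT=\gen{\cK,\cC}$, where $\cK=\gen{X_1,X_2}$ is the derived category of a graded Kronecker quiver and $\cC$ has a full exceptional collection. Each homogeneous line $\lambda\subset\Hom(X_1,X_2)$ has as its cone a loop $S_\lambda$. These loops are pairwise orthogonal, and any two of them are the objects $B_a,B_b$ of a presentation of $\cK$. The indecomposable objects of $\cK$ outside the $\gen{S_\lambda}$ are exceptional objects $O_n$, $n\in\mathbb Z$, with $h(O_m,O_n)=|n-m+1|$ and $h(O_n,S_\lambda)=1$.

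Let $Y\in\cC$ be exceptional. Lemma~\ref{l:so} gives $h(O_n,Y)\le2$ for all $n$. With Proposition~\ref{p:free}, this shows that the projection of $Y$ is a sum of at most two distinct $S_\lambda$. Suppose that two occur for a member $Y$ of a full exceptional collection of $\cC$. Then $\gen{X_1,X_2,Y}$ is presented by three edges joining two marked points, in the same order at both. Lemma~\ref{l:remove} decomposes it into an exceptional object and a handle, and Case~2 applies.

Otherwise, Theorem~\ref{t:attached} applied to each $S_\lambda$ gives $\cC=\prod_\lambda\cC_\lambda$. Here the projection of $\cC_\lambda$ lies in $\gen{S_\lambda}$, and $\cC_\lambda$ has a full exceptional collection of attached objects, as well as a presentation as in that theorem. Let $r$ be the number of non-zero factors. If $r\le2$, we add the factors to $\cK$ one at a time by Proposition~\ref{p:final}. Its last assertion and Lemma~\ref{l:face} ensure that the second loop is still of the form $B_a$ after the first step.

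Let $r\ge3$. The two arrows of $\cK$ then have the same degree. Suppose first that $h=1$ for all pairs in each attached collection. Each $\cC_\lambda$ is then presented by a linear quiver of type $\mathbf A$, and its boundary module is exceptional. So the class $s$ in Proposition~\ref{p:final} vanishes. Thus $\cT$ is the derived category of a squid algebra, and hence of a canonical algebra \cite{BB}. Since it is not wild, it is of Euclidean or tubular type, and so of type (1) or (2).

Suppose finally that the collection of some $\cC_\lambda$ contains a pair with $h=0$ or $h=2$. Put $\cT_1=\gen{\cK,\prod_{\nu\ne\lambda}\cC_\nu}$. We apply Lemma~\ref{l:half} with $P=S_\lambda$. If $h=0$, take for $Y$ the sum of the pair. If $h=2$, take the sum of $N$ distinct exceptional objects of the Kronecker category generated by the pair, use the triangular bound, and let $N\to\infty$. In both cases,
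\begin{equation}\label{e:last}
h(X,S_\lambda)^2\le2e'(X)
\end{equation}
for every $X\in\cT_1$ such that $x_{S_\lambda}$ annihilates $\Hom(X,S_\lambda)$.

For a member $Z$ of the collection of $\cC_\nu$ with $\nu\ne\lambda$, put $\hat Z=\cone(X_2\to Z)$. These objects are exceptional and distinct, and satisfy $h(\hat Z,S_\lambda)=1$. Those which come from different $\nu$ are orthogonal. If there were three or more, we could choose $\hat Z_1,\hat Z_2,\hat Z_3$ with $\hat Z_1$ orthogonal to the other two. Then $X=\hat Z_1^{\,3}\oplus\hat Z_2\oplus\hat Z_3$ would have $h(X,S_\lambda)=5$ and $e'(X)\le9+3$, contrary to \eqref{e:last}.

So there are exactly two, and $\cT_1$ is the derived category of the squid of type $(2,2)$. This is also the derived category of the quiver of type $\widetilde{\mathbf A}_3$ with two sources and two sinks, which is presented by two special half-edges at one marked point $a$. The loop $S_\lambda$ is a simple homogeneous regular module, and becomes $B_a$ after rescaling one arrow of the quiver. Proposition~\ref{p:final} applies to $\gen{\cT_1,\cC_\lambda}$ and completes the proof. \qed

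\subsection{Consequences}

\begin{corollary}
Each of the following categories is tame if and only if all its connected factors are in the list of Theorem~\ref{t:main}:
\begin{enumerate}
\item[(a)] $\per A$, for a dg algebra $A$ with $H^{>0}A=0$ and $\dim H^*A<\infty$;
\item[(b)] the category of dg modules with finite-dimensional cohomology, over a smooth dg algebra $A$ with $H^{>0}A=0$ and $\dim H^0A<\infty$;
\item[(c)] the thick subcategory generated by the simple modules, over a noetherian quotient of the completed path algebra of a finite quiver which has finite global dimension.
\end{enumerate}
In particular, a derived tame connective dg algebra which is smooth and proper is derived equivalent to a graded algebra with zero differential.
\end{corollary}
\begin{proof}
In (a), the object $A$ is silting. In (b) and (c), the simple modules form a positive system, and they generate a proper category because they are perfect.
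\end{proof}

\begin{example}
Closed gluings occur already among associative algebras. Let $\Lambda_1=k[x]/(x^2)$ with $|x|=0$. Let $\Lambda_2$ be given by two special half-edges of degree zero at one marked point, so that $|x_{a_2}|=1$. The bimodule of Definition~\ref{d:closed} has its cohomology in a single degree. It is the non-split self-extension of $F_{a_2}$, on which $x$ acts by the non-zero nilpotent endomorphism. So the closed gluing is derived equivalent to a finite-dimensional algebra with five simple modules and infinite global dimension.
\end{example}

\end{document}
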